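\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\RHom}{R\mathcal{H}om}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\diag}{diag}
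\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{section}

\title[Rational curves of sheaves and constant cycle surfaces]{Rational curves of sheaves and constant cycle surfaces on hyperk\"ahler fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Voisin's conjecture on the orbits of points under rational equivalence for all polarized fourfolds of $K3^{[2]}$-type whose polarization has divisibility two and square congruent to $6$ modulo $16$. This covers every second moduli space in divisibility two, and in particular the Debarre--Voisin fourfolds. The constant cycle surfaces predicted by the conjecture are obtained by deforming, along its Hodge locus, a rational curve of self-dual complexes which joins a rigid object to three copies of the complex attached to a point.
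\end{abstract}

\maketitle

\section{Introduction}

One of the main reasons to study rational curves on symplectic varieties is the information they carry about zero-cycles. On a projective $K3$ surface, all points lying on rational curves have the same class \cite{BV04}. Voisin has proposed the following picture in higher dimension. Let $X$ be a projective irreducible symplectic manifold of dimension $2n$. A subvariety of $X$ is a \emph{constant cycle subvariety} if all its points are rationally equivalent in $X$. Let $S_iX$ be the union of the constant cycle subvarieties of dimension at least $i$. It is a countable union of closed subsets.

\begin{conj}[{\cite[Conjecture 0.4]{Voi16}}]\label{conj}
One has $\dim S_iX=2n-i$ for $0\leq i\leq n$.
\end{conj}

Voisin shows that $\dim S_iX\leq 2n-i$, and that the components of this dimension are algebraically coisotropic. The conjecture is thus an existence statement. It is the starting point of her approach to Beauville's splitting of the Bloch--Beilinson filtration on $\CH_0(X)$. The case $i=n$, which asks for a Lagrangian constant cycle subvariety, goes back to a question of Pacienza.

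A uniruled divisor settles the case $i=1$. Such divisors can be found on the general member of a moduli space because their rulings deform along their Hodge locus. This is proved in \cite{Ran95,CMP} for manifolds, and by Lehn, Mongardi and Pacienza \cite{LMP} for primitive symplectic varieties. Constant cycle subvarieties of higher dimension have no comparable deformation theory, and the known cases of the conjecture are of two kinds. The first kind has Picard rank at least two: Hilbert schemes of points \cite{Voi16}, generalized Kummer varieties \cite{Lin16}, moduli spaces of stable objects on $K3$ surfaces \cite{SYZ20,MZ20} and, for $i=n$, Lagrangian fibrations \cite{Lin20}. See \cite{MPP26} for recent work on abelian surfaces. The second kind consists of a few locally complete families with an explicit projective model: varieties of lines on cubic fourfolds and the Lehn--Lehn--Sorger--van Straten eightfolds \cite{Voi16}, and double EPW sextics, see \cite{Zha24}.

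Our main result treats a whole arithmetic progression of degrees and uses no projective model. We write $q$ for the Beauville--Bogomolov--Fujiki form.

\begin{thm}\label{thm:main}
Let $X$ be a projective fourfold of $K3^{[2]}$-type. Suppose that there is a class $h\in\NS(X)$ such that
\[
q\bigl(h,H^2(X,\Z)\bigr)\subset 2\Z\qquad\text{and}\qquad q(h)\equiv 6 \pmod{16}.
\]
Then $X$ contains a constant cycle surface, and Conjecture~\ref{conj} holds for $X$.
\end{thm}

A primitive polarization on such a fourfold has divisibility one or two. In divisibility two there is one moduli space, irreducible of dimension $20$, for each degree $q(h)\equiv 6\pmod 8$. The theorem applies to all members of every second of these spaces, hence to a positive proportion of all the moduli spaces of polarized fourfolds of $K3^{[2]}$-type. The first degree, $6$, is Voisin's case of the varieties of lines. The next two, $22$ and $38$, are those of the Debarre--Voisin and the Iliev--Ranestad fourfolds, see \cite{DV10,DM19}.

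\begin{cor}\label{cor:main}
Conjecture~\ref{conj} holds for all smooth Debarre--Voisin and Iliev--Ranestad fourfolds. Moreover, if $X$ is as in Theorem~\ref{thm:main} and has Picard rank one, the points of all constant cycle surfaces of $X$ have one and the same class $o_X\in\CH_0(X)$.
\end{cor}

We do not settle the conjecture for the remaining polarizations, see Remark~\ref{rmk:limits}.

Let us describe the proof. To a point $x\in X$ one attaches a twisted complex $W_x$ of rank two on $X$, whose fourth Chern class is $[x]$. Suppose that, for a two-dimensional set of points $x$, the complex $W_x^{\oplus 3}$ is joined to one fixed complex by a family over $\P^1$. Then these points are rationally equivalent. We therefore deform rational curves in a space of complexes on $X$, instead of curves or surfaces in $X$.

On the Hilbert square of a double plane $S$, we write down such a curve by means of a $3\times3$ matrix. It is a curve of sheaves on $S$ with the non-primitive Mukai vector $3(1,0,-1)$, and it starts at a most singular point of the corresponding moduli space. It is invariant under a symmetry of order four which involves duality, and its other end is rigid as a self-dual object. In the manner of Bogomolov and Mumford, we attach four rational tails in order to give it any of the required degrees. We then show in Theorem~\ref{thm:def} that it deforms along its Hodge locus, with $x$ moving in a surface. The key point is to prescribe the curve \emph{to first order} at its singular end, which removes the obstructions concentrated there.

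Several ingredients come from earlier work. The complex $W_x$ and its deformations are due to Markman \cite{Mar02} and Markman--Mehrotra \cite{MM15}, and its use for zero-cycles is the idea of Marian--Zhao \cite{MZ20}. We pass from $S$ to $S^{[2]}$ by a theorem of Addington \cite{Add16}. Counting dimensions over the whole Kuranishi space is Ran's argument, as in \cite[Proposition~3.5]{LMP}. The model for our surface is the surface of triple lines of a cubic fourfold \cite{Voi08}. The rigid end is suggested by the exterior square of O'Grady's modular bundle of rank four \cite{OG22,Fat23,OG24}, although we use no property of that bundle.

\section{Preliminaries}\label{sec:prelim}

We recall a specialization property in \ref{ss:spec}, compare two dualities in \ref{ss:duality}, and collect the deformation theory we need in \ref{ss:def}. We work over $\C$. Duals, restrictions and tensor products of complexes are derived.

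\subsection{Constant cycle surfaces in families}\label{ss:spec}
On the fourfolds we consider, $\CH_0$ is torsion free by Roitman's theorem, so rational equivalence of points can be tested with rational coefficients.

\begin{lem}\label{lem:spec}
Let $Y\to T$ be a smooth projective family over a complex variety. The points $t\in T(\C)$ such that $Y_t$ contains a constant cycle surface form a countable union of closed subsets. If the fiber over a morphism $\Spec\overline{\C((t))}\to T$ contains such a surface, then so do the fibers over all complex points in the closure of its image.
\end{lem}
\begin{proof}
This is standard. Relative Hilbert schemes, and the parameter spaces for rational equivalences, have countably many components. A limit of constant cycle surfaces is one, because rational equivalence specializes. For the last assertion, the given fiber is isomorphic, as an abstract scheme, to the fiber over a very general point of the closure.
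\end{proof}

\subsection{Duality on a $K3$ surface and on its Hilbert square}\label{ss:duality}
Let $S$ be a projective $K3$ surface, $X_0=S^{[2]}$, and $\cI$ the universal ideal sheaf on $S\times X_0$. We write $I_x$ for the ideal of $x\in X_0$, and $H^2(X_0,\Z)=H^2(S,\Z)\oplus\Z\delta$ with $q(\delta)=-2$ as usual. A \emph{twisted} complex on $X_0$ is a complex of weight one on the $\mu_2$-gerbe of square roots of $\cO(\delta)$. This gerbe extends uniquely to every infinitesimal deformation of $X_0$. A subscript on $\RHom$ indicates the space to which we push forward. Define
\[
\Phi(E)=\RHom_{X_0}(\cI,E)[1]\otimes\cO(-\delta/2),
\]
\[
\tau(E)=\cone\bigl(R\Gamma(E^\vee)\otimes\cO_S\to E^\vee\bigr).
\]
Thus $\tau$ is duality followed by the spherical twist in $\cO_S$. It is an anti-equivalence of $D^b(S)$, and $\tau^2\cong\mathrm{id}$ because duality conjugates the twist to its inverse. Both functors are defined for families of perfect complexes.

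\begin{lem}\label{lem:Phi}
\begin{enumerate}
\item The complex $\Phi(E)$ has rank $2\rk E-\chi(E)$ and first Chern class $c_1(E)+\frac12\chi(E)\delta$.
\item We have $\tau\cI\cong\cI\otimes\cO(\delta)$, and $\Phi(\tau E)\cong\Phi(E)^\vee$ functorially in families.
\item For a perfect complex $\cE$ on $T\times S$, put $K=\RHom_T(\cE,\cE)$. Then $\RHom_T(\Phi\cE,\Phi\cE)\cong K\oplus K[-2]$, the first summand being embedded by $\Phi$.
\end{enumerate}
\end{lem}
\begin{proof}
By Serre duality, $\RHom_{X_0}(\cI,E)[1]$ is dual to $R\mathrm{pr}_{X_0*}(\cI\otimes E^\vee)[1]$. The class of the latter is $[(E^\vee)^{[2]}]-\chi(E)[\cO]$. So the former has rank $2\rk E-\chi(E)$ and first Chern class $c_1(E)+\rk(E)\delta$, which gives (1).

Addington \cite[Theorem~2]{Add16} shows that the functor with kernel $\cI$, followed by its right adjoint, has kernel $\cO_\Delta\oplus\cO_\Delta[-2]$. The unit of adjunction is nonzero, hence is the inclusion of the first summand up to a scalar. This gives (3).

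The fiber of $\tau(E)$ at $p\in S$ is $R\Hom(E,I_p)[1]$, where $I_p$ is the ideal of $p$. For $E=I_x$ we have $\Ext^2(I_x,I_p)=0$, and $\Hom(I_x,I_p)\neq0$ exactly when $p$ is in the support of $x$. Hence $\tau(I_x)$ is a torsion free sheaf, singular exactly at these points. Its Mukai vector is $(1,0,-1)$. So $\tau$ induces an endomorphism of $X_0$ which fixes the reduced subschemes, and $\tau\cI\cong\cI\otimes M$ for a line bundle $M$ on $X_0$. Restricting to $\{p\}\times X_0$ and applying the first paragraph to $E=I_p$, we find $M=\cO(\delta)$. Finally
\[
\RHom_{X_0}(\cI,\tau E)\cong\RHom_{X_0}(E,\cI)(\delta)\cong\RHom_{X_0}(\cI,E)^\vee[-2](\delta),
\]
which proves (2).
\end{proof}

\subsection{Deformations of complexes}\label{ss:def}
Let $Y$ be a proper scheme and $F$ a possibly twisted perfect complex on $Y$ with no negative self-extensions. Let $\Lambda'\to\Lambda$ be a small extension of Artin rings with kernel $I$, and $Y_{\Lambda'}$ a flat deformation of $Y$. The obstruction to lifting a deformation $F_\Lambda$ lies in $\Ext^2(F,F)\otimes I$. If it vanishes, the lifts form a torsor under $\Ext^1(F,F)\otimes I$. If $F$ is simple, the functor of isomorphism classes of deformations is pro-representable. We refer to \cite{Lie06,HT10} and, for ringed topoi, to \cite[Chapter ``Deformation Theory'']{Stacks}.

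We need a \emph{framed} variant. Let $D_{\Lambda'}\subset Y_{\Lambda'}$ be a relative Cartier divisor and $H_{\Lambda'}$ a perfect complex on it, again with no negative self-extensions on the closed fiber. A framing is an isomorphism $F_\Lambda|_{D_\Lambda}\cong H_\Lambda$. It glues $F_\Lambda$ and $H_{\Lambda'}$ to a perfect complex on $Y_\Lambda\cup D_{\Lambda'}$, a closed subscheme of $Y_{\Lambda'}$ with square zero ideal $\cO_Y(-D)\otimes I$. The statements above thus hold for framed complexes, with the groups $\Ext^k(F,F(-D))$. If these vanish for $k\leq0$, framed complexes have no automorphisms and their deformation functor is pro-representable.

These constructions are functorial. An integral functor acts on tangent and obstruction spaces by the induced maps, and duality acts by $a\mapsto-a^\vee$. If a finite group acts on one of these deformation functors, trivially on the base, then the fixed subfunctor is pro-representable and is governed by the invariant parts of $\Ext^1$ and $\Ext^2$. Indeed, the obstruction of a fixed element is invariant, and a finite group acting on a complex affine space has a fixed point.

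\section{A rational curve of sheaves on a double plane}\label{sec:curve}

In this section we construct the curve to be deformed and compute its obstruction space. Everything takes place on a single $K3$ surface.

\begin{setting}\label{setting}
Fix an integer $e\geq3$ and a $K3$ surface $S$ with
\[
\Pic S=\Z H\oplus\Z\Gamma,\qquad H^2=2,\quad H\cdot\Gamma=e,\quad\Gamma^2=-2,
\]
and $H$ nef. It exists by the surjectivity of the period map. On $X_0=S^{[2]}$ put
\[
h=2H+4\Gamma-3\delta .
\]
This class is primitive of divisibility two, and $q(h)=16e-42$. As $e$ varies we obtain all positive integers congruent to $6$ modulo $16$.
\end{setting}

Comparing discriminants, $(H\cdot L)^2-2L^2\geq e^2+4$ for every class $L$ not proportional to $H$. So every $(-2)$-curve has degree at least $e$, and there is no elliptic curve of degree one. It follows that $\Gamma$ is a smooth rational curve and that $H$ defines a finite double cover $\pi:S\to\P^2$. Since $\Gamma$ is not a multiple of $H$, it maps birationally onto a plane curve of degree $e$.

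\subsection{The main component}
Write $\P^2=\P(V)$ for the space of lines in $V$. Put $P_1=\cO_S(-H)$ and $P_2=\pi^*\Omega_{\P^2}(1)$. Using $\pi_*\cO_S=\cO\oplus\cO(-3)$ we find $R\Hom(P_1,P_2)=V$. The cokernel of $0\neq v\in V$ is the ideal of $\pi^{-1}[v]$. These subschemes form a Lagrangian plane $\Pi\subset X_0$. For a matrix $B$ with entries in $V$, let $E(B)$ be the cone of the corresponding map from a sum of copies of $P_1$ to a sum of copies of $P_2$.

The Euler sequence gives $\tau P_1\cong P_2[1]$ and $\tau P_2\cong P_1[1]$. The induced endomorphism of $V$ preserves every line, by Lemma~\ref{lem:Phi}(2). So it is a scalar, which we normalize to be $1$. Therefore, also in families,
\begin{equation}\label{eq:transpose}
\tau E(B)\cong E(B^T).
\end{equation}

Choose a basis $v_0,v_1,v_2$ of $V$, to be specified in Lemma~\ref{lem:zero}, and let $x\in\Pi$ be the point given by $v_0$. Let $C_0=\P^1$ with coordinates $(u:w)$, and put $0=(0:1)$ and $\infty=(1:0)$. Let $A=\cO(-1)\oplus\cO^{\oplus2}$ and consider
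\[
B(u,w)=\begin{pmatrix} w^2v_0&uv_1&uv_2\\ -uv_1&0&v_0\\ -uv_2&-v_0&0\end{pmatrix}\colon A\boxtimes P_1\longrightarrow A^\vee\boxtimes P_2 .
\]
We set $\cE=E(B)$ on $C_0\times S$. Rows and columns are numbered $0,1,2$, and $E_{jk}$ denotes an elementary matrix. On the chart $w=1$ write
\begin{equation}\label{eq:chart}
B=b_0v_0+u(b_1v_1+b_2v_2)=b_0\bigl(v_0+u(Y_1v_1+Y_2v_2)\bigr),
\end{equation}
so that $Y_1=E_{01}-E_{20}$ and $Y_2=E_{02}+E_{10}$. These are regular nilpotent matrices with opposite flags. Hence only scalars commute with both.

Let $G\cong\Z/4$ be generated by $g(u,w)=(iu,w)$, and let $J=\diag(1,i,i)$. One checks that $JB(iu,w)^TJ=B(u,w)$. By \eqref{eq:transpose} we get an isomorphism
\begin{equation}\label{eq:sym}
g^*\tau\cE\cong\cE .
\end{equation}
In terms of the last factor of \eqref{eq:chart}, this symmetry is given by the anti-automorphism
\[
Y^*=b_0^{-1}J(b_0Y)^TJ=QY^TQ^{-1},\qquad Q=b_0^{-1}J,
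\]
of $\Mat_3$. Its eigenvalues are those of $b\mapsto Jb^TJ$. The latter operator is $1$ on $E_{00}$ and $E_{12}-E_{21}$, it is $\pm i$ on $E_{0j}\pm E_{j0}$ for $j=1,2$, and it is $-1$ on the symmetric lower right block. So
\begin{equation}\label{eq:mult}
\text{the eigenvalues $i^{-k}$ of $*$, for $k=0,1,2,3$, have multiplicities } (2,2,3,2).
\end{equation}
The eigenspace $\mathfrak m$ for $k=1$ is spanned by $Y_1$ and $Y_2$.

Let $K=\RHom_{C_0}(\cE,\cE)$. The complex $\cE$ is pulled back from $C_0\times\P^2$, and $(\cO(-1),\Omega(1))$ is a strong exceptional pair. By the projection formula and Serre duality,
\begin{equation}\label{eq:K}
K\cong K'\oplus K'^\vee[-2],\quad K'=\bigl[\End A\oplus\End A^\vee\to A^\vee\otimes A^\vee\otimes V\bigr],
\end{equation}
where $K'$ is placed in degrees $0$ and $1$.

\begin{lem}\label{lem:fibers}
We have $\cE_0\cong I_x^{\oplus3}$. All other fibers of $\cE$ are simple vector bundles of rank three.
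\end{lem}
\begin{proof}
The first claim follows from \eqref{eq:chart}. Let $u\neq0$. For $a\neq0$ in $\C^3$, the three entries of $Ba$ span at least a plane in $V$. To see this, use the last two entries if $a_0\neq0$, and the first entry together with one of the others if $a_0=0$. Hence $B$ is injective at every point of $S$, and the fiber is a vector bundle.

By \eqref{eq:K}, its endomorphisms are the pairs of matrices intertwining $B$. For $w\neq0$ these are scalar, by the property of $Y_1,Y_2$ noted above. At $\infty$ the matrix $B$ is the generic skew matrix. Every line of $\C^3$ is the kernel of one of its specializations, and is thus preserved by any endomorphism. Again we get only scalars.
\end{proof}

The isomorphism \eqref{eq:sym} defines an action of $G$ on the cohomology of $K$, with the sign convention of \ref{ss:def}. On $H^1$ it is the action on first order deformations. In particular, by Lemma~\ref{lem:Phi}(2),
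\begin{equation}\label{eq:fiber0}
g \text{ acts on } H^1(K|_0)=T_xX_0\otimes\Mat_3 \text{ by } \mathrm{id}\otimes *.
\end{equation}
Let $N$ be the quotient of the sheaf $H^1(K)$ by its torsion. It is a vector bundle of rank $20$, and the trace of the Yoneda product is a symplectic form $\sigma$ on it. This form is $G$-invariant. Indeed, $\tau$ reverses products and acts on $H^2(K)/\text{torsion}\cong\cO_{C_0}$ through a constant, so $g$ multiplies $\sigma$ by a constant. The constant is $1$, because the pairing is nonzero on the fixed subspace $T_xX_0\otimes 1$ of $H^1(K|_0)$.

\begin{prop}\label{prop:main-component}
\begin{enumerate}
\item We have $H^0(K)=\cO_{C_0}$. The sheaf $H^2(K)$ is the sum of $\cO_{C_0}$ and a sheaf supported at $0$ and killed by $u$.
\item The space $H^1(C_0,N(-[0]))^G$ has dimension $3$.
\item If a $G$-invariant global section of $H^1(K)$ has value $y\otimes1$ in $H^1(K|_0)$, then $y\in T_x\Pi$.
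\end{enumerate}
\end{prop}
\begin{proof}
On the chart $w=1$ the complex $K'$ is quasi-isomorphic to
\[
\Mat_3\otimes\cO\longrightarrow\Mat_3^{\oplus2}\otimes\cO,\qquad a\longmapsto u\,([a,Y_1],[a,Y_2]).
\]
With Lemma~\ref{lem:fibers}, this shows that $H^0(K')=\cO_{C_0}$ and that the torsion of $H^1(K')$ is $(\cO/u)^{\oplus8}$. Now (1) follows from \eqref{eq:K}.

Let $N'=H^1(K')/\text{torsion}$. It has rank $10$ and degree $18-8=10$. It is globally generated, being a quotient of $A^\vee\otimes A^\vee\otimes V$. It is a Lagrangian subbundle of $N$, and it is $G$-stable by \eqref{eq:transpose}. So we have an equivariant exact sequence
\[
0\to N'\to N\to N'^\vee\to0 .
\]

Let us compute the action on the fibers of $N'$. At $\infty$, the element $g$ acts on first order deformations of the skew matrix $B$ by $\dot B\mapsto-\dot B^T$. Skew deformations are trivial, because $B$ has an open orbit in $\bigwedge^2\C^3\otimes V$ under $\mathrm{GL}(\C^3)$. So $g=-1$ on $N'_\infty$, and hence
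\begin{equation}\label{eq:infty}
g=-1\quad\text{on}\quad N_\infty=\Ext^1(\cE_\infty,\cE_\infty).
\end{equation}
The fiber $N'_0$ is the cokernel of the injective map $\Mat_3/\C\to\Mat_3^{\oplus2}$ given by the commutators with $Y_1$ and $Y_2$. If $a^*=i^{-k}a$, then $[a,Y_j]^*=[Y_j^*,a^*]=i^{-(k+3)}[a,Y_j]$. By \eqref{eq:mult}, the eigenvalues $i^{-k}$ on $N'_0$ therefore have multiplicities
\[
(4,4,6,4)-(2,3,2,1)=(2,1,4,3).
\]

A nonzero section of $N'^\vee$ vanishes nowhere, since $N'$ is globally generated. An invariant one vanishes at $\infty$. So $H^0(N'^\vee)^G=0$. Thus a section as in (3) maps into $N'$, and is orthogonal to all local sections of $H^1(K')$. The values of these at $0$ include $T_x\Pi\otimes1$. We get $y\in(T_x\Pi)^\perp=T_x\Pi$, which is (3).

For (2), we have $H^1(N'(-[0]))=0$, so we may replace $N$ by $N'^\vee$. The invariant sections of $N'^\vee(-[0])$ form a vector bundle $\overline N$ of rank $10$ on $C_0/G\cong\P^1$. Its pullback is a subsheaf of $N'^\vee$. The colength at $\infty$ is $2\cdot10=20$. At $0$, an eigenvalue $i^{-k}$ of $N'_0$ contributes $4-k$, so the colength is $8+3+8+3=22$. Hence
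\[
\deg\overline N=\tfrac14(-10-20-22)=-13,\qquad\chi(\overline N)=-3 .
\]
As $H^0(\overline N)=0$, this proves (2).
\end{proof}

\subsection{The tails}
Put $F=\cO_\Gamma(-1)$. The bundles which admit a nonzero map to $F$ form a uniruled divisor in the moduli space of simple sheaves. We first show that $C_0$ meets it transversally at some point.

The bundles $P_j^\vee|_\Gamma$ are globally generated of degree $e$. So $R\Hom(P_j,F)$ is a vector space of dimension $e$ in degree zero. For $v\in V$ let $M(v):\Hom(P_2,F)\to\Hom(P_1,F)$ be the induced map. It computes $R\Hom(E(v),F)$, so it is invertible when $[v]\notin\pi(\Gamma)$. For degree reasons, $\det M$ is then the reduced equation of $\pi(\Gamma)$. Write $M_j=M(v_j)$. On the chart $w=1$, the complex $\RHom_{C_0}(\cE,F)$ is given by a square matrix with determinant
\[
\Theta(u)=\det\bigl(b_0^T\otimes M_0-u\,b_1\otimes M_1-u\,b_2\otimes M_2\bigr).
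\]

\begin{lem}\label{lem:zero}
For a suitable basis $v_0,v_1,v_2$, the polynomial $\Theta$ has a simple root $u_0\neq0$.
\end{lem}
\begin{proof}
We have $\tau F\cong F[-1]$, hence $R\Hom(\tau E,F)\cong R\Hom(E,F)^\vee[-1]$. By \eqref{eq:sym}, the divisor of $\Theta$ is $G$-invariant. So $\Theta$ is a polynomial in $u^4$ when $\Theta(0)\neq0$, and by continuity for every basis.

Take first for $[v_0]$ a smooth point of $\pi(\Gamma)$ which is not a flex, and for $[v_1]$ another point of its tangent line. Then $M_0$ has corank one. In suitable bases,
\[
M_0=\begin{pmatrix}0&0\\0&1_{e-1}\end{pmatrix},\qquad M_j=\begin{pmatrix}m_j&\alpha_j\\ \beta_j&*\end{pmatrix}\quad(j=1,2).
\]
Our choices mean that $m_1=0$, $m_2\neq0$ and $\alpha_1\beta_1\neq0$. Taking a Schur complement, $\Theta$ is a unit of $\C[[u]]$ times the determinant of the $3\times3$ matrix
\[
-u\,m_2b_2-u^2\sum_{j,k=1}^2(\alpha_j\beta_k)\,b_jb_0b_k+O(u^3).
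\]
Row and column $1$ of $b_2=E_{02}-E_{20}$ vanish. The $(1,1)$ entry of $b_jb_0b_k$ is $-1$ for $j=k=1$, and zero otherwise. Therefore $\Theta=\pm m_2^2(\alpha_1\beta_1)u^4+O(u^5)$, which has a simple root at the origin as a polynomial in $u^4$. Now move $[v_0]$ slightly off $\pi(\Gamma)$. This root stays simple, and it becomes nonzero because $\Theta(0)=\pm(\det M_0)^3$.
\end{proof}

We fix such a basis from now on. Let $n=(u_0:1)$ and $E=\cE_n$, and let $b\in N_n=\Ext^1(E,E)$ be the Kodaira--Spencer class of $u\partial_u$. As the root is simple, $\Hom(E,F)$ is spanned by one map $\varphi$, and
\begin{equation}\label{eq:transversal}
\varphi\circ b\neq0\quad\text{in }\Ext^1(E,F).
\end{equation}
Hence $E|_\Gamma\cong\cO(1)\oplus\cO\oplus\cO(-1)$, and $\varphi$ is surjective. Let $E'=\ker\varphi$. We have $\Hom(F,E')=0$, and also $\Hom(E',F)=0$ because $\Ext^1(F,F)=0$. By Riemann--Roch, $\Ext^1(F,E')$ has dimension two. Let $R=\P(\Ext^1(F,E'))$, with its universal extension
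\begin{equation}\label{eq:ruling}
0\to\cO_R\boxtimes E'\to\cE_R\to\cO_R(-1)\boxtimes F\to0 .
\end{equation}
We also write $n$ for the point of $R$ corresponding to $E$.

\begin{lem}\label{lem:ruling}
The fibers of $\cE_R$ are simple. The Kodaira--Spencer map embeds $T_R$ as a subbundle of the symplectic bundle $N_R$ of their first self-extensions, and $T_R^\perp/T_R$ is trivial. If $a$ spans $T_{R,n}$, then $\sigma(a,b)\neq0$.
\end{lem}
\begin{proof}
Let $E_r$ be a fiber, with quotient map $\varphi_r:E_r\to F$. Then $\Ext^1(F,E_r)$ is the line $T_{R,r}$, and $\Hom(E',E_r)=\End(E')$. We get an exact sequence
\[
0\to\End(E_r)\to\End(E')\to\Ext^1(F,E_r)\to\Ext^1(E_r,E_r).
\]
The last arrow is the Kodaira--Spencer map. It is Serre dual to the map $\Ext^1(E_r,E_r)\to\Ext^1(E_r,F)$ induced by $\varphi_r$. At $r=n$, we deduce from \eqref{eq:transversal} that it is injective and that $\sigma(a,b)\neq0$. Since $E$ is simple, so is $E'$. The sequence now shows that, for all $r$, the sheaf $E_r$ is simple and the last arrow is injective.

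By the same duality, $T_{R,r}^\perp=\Ext^1(E_r,E')$. The restriction map to $\Ext^1(E',E')$ has kernel $T_{R,r}$. Its source has dimension $19$ and its target has dimension $18$. So it identifies $T_R^\perp/T_R$ with $\Ext^1(E',E')\otimes\cO_R$.
\end{proof}

\subsection{The nodal curve}
Let $\cC\to\Spec\C[\varepsilon]$ be the blow up of $C_0\times\Spec\C[\varepsilon]$ at the four points $(g^jn,0)$. The group $G$ acts on it over the base. The central fiber $C$ is the union of $C_0$ and four tails. We identify the tail at $n$ with $R$. We extend $\cE$ to $C\times S$ by gluing $(g^*\tau)^j\cE_R$ on the tail $g^{-j}R$, for $j=0,\dots,3$. The fibers at the nodes are simple, so \eqref{eq:sym} extends to $C$ after rescaling on each tail.

From now on $\cE$, $K$ and $N$ refer to the whole curve $C$. Proposition~\ref{prop:main-component}(1) remains true on $C$. Put $D=2[0]$.

\begin{prop}\label{prop:nodal}
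\begin{enumerate}
\item The complex $\Phi(R\mathrm{pr}_{S*}\cE)$ has rank $6$ and first Chern class $-h$.
\item The cokernel of the connecting map
\[
\partial:H^1\bigl(K(-[0])|_0\bigr)^G\to H^2(C,K(-D))^G
\]
has dimension $4$.
\item The family $\cE$ does not extend to $\cC$ modulo $\varepsilon^2$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The component $C_0$ contributes $\chi(A^\vee)[P_2]-\chi(A)[P_1]=4[P_2]-2[P_1]$ to the class of $R\mathrm{pr}_{S*}\cE$. By \eqref{eq:ruling} and $[\tau F]=-[F]$, each tail adds $-[F]$. By Lemma~\ref{lem:Phi}(1), both $\Phi(P_j)$ have first Chern class $-H+\frac32\delta$, and $\Phi(F)$ has first Chern class $\Gamma$. The ranks of $\Phi(P_1),\Phi(P_2),\Phi(F)$ are $-1,1,0$. The claim follows.

(2) The cokernel is the image of $H^2(C,K(-2[0]))^G$ in $H^2(C,K(-[0]))^G$. For $j=1,2$ we have exact sequences
\[
0\to H^1\bigl(C,N(-j[0])\bigr)\to H^2\bigl(C,K(-j[0])\bigr)\to H^0\bigl(C,H^2(K)(-j[0])\bigr)\to0 .
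\]
The map from $j=2$ to $j=1$ is surjective on the left terms. It is zero on the right terms, by Proposition~\ref{prop:main-component}(1). So the cokernel is $H^1(C,N(-[0]))^G$. Since $G$ permutes the tails freely, we have an exact sequence
\begin{multline*}
H^0(C_0,N(-[0]))^G\oplus H^0(R,N_R)\to N_n\to H^1(C,N(-[0]))^G\\
\to H^1(C_0,N(-[0]))^G\oplus H^1(R,N_R)\to0 .
\end{multline*}
By Lemma~\ref{lem:ruling}, the bundle $T_R^\perp$ is globally generated, and $N_R/T_R^\perp\cong\cO(-2)$. So $h^1(R,N_R)=1$, and the image of the first arrow contains $a^\perp$. It also contains $b\notin a^\perp$, which is the value of the invariant section defined by $u\partial_u$. The first arrow is thus surjective, and Proposition~\ref{prop:main-component}(2) gives the dimension $3+1$.

(3) An extension would define a map $f$, from a neighborhood of $R$ in $\cC$ modulo $\varepsilon^2$, to the moduli space of simple sheaves on $S$. This space is smooth and symplectic \cite{Muk84}. Put $y=u-u_0$ and $r=\varepsilon/y$. In local coordinates near the node,
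\[
f=f_R(r)+f_0(y)+\varepsilon f_1(r,y),
\]
where $f_0(0)=0$ and $f_0'(0)$ is a nonzero multiple of $b$. The coordinate $1/r$ trivializes $\cC$ along $R\setminus\{n\}$. There $\partial f/\partial\varepsilon$ is a section $s$ of $N_R$, and substituting $y=\varepsilon/r$ shows that $s$ has polar part $f_0'(0)/r$ at $n$. The $1$-form $\sigma(df_R,s)$ on $R$ then has a single pole. Its residue is a nonzero multiple of $\sigma(a,b)$, which contradicts the residue theorem.
\end{proof}

\section{Deforming the curve along its Hodge locus}\label{sec:deform}

We now transport the curve to $X_0$ by means of $\Phi$ and let $X_0$ move. In this section all parameter spaces are formal. Let $\cX\to\Def(X_0)$ be the universal deformation. Its base is smooth of dimension $21$. The Hodge locus $\Def(X_0,h)$, over which the line bundle of class $h$ extends, is a smooth hypersurface in it. Let $U$ be the completion of $\cX$ at $x$, which is smooth of dimension $25$.

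\subsection{The two ends}
Put $W=\Phi(I_x)$. By Lemma~\ref{lem:Phi}, both $W$ and $\Phi(\cE_\infty)$ are simple and self-dual, that is, isomorphic to their duals. The first part of the next lemma is a local form of a construction of Markman and Mehrotra \cite{MM15}. Duality gives a short proof.

\begin{lem}\label{lem:ends}
\begin{enumerate}
\item There is a self-dual twisted perfect complex $\cW$ on $U\times_{\Def(X_0)}\cX$ which extends the family $\Phi(I_{x'})$, for $x'$ in the completion of $X_0$ at $x$. Away from the diagonal it is a vector bundle of rank two.
\item Over any given infinitesimal deformation of $X_0$, the complex $\Phi(\cE_\infty)$ has at most one self-dual deformation, up to isomorphism.
\end{enumerate}
\end{lem}
\begin{proof}
Duality is an involution of both deformation functors. Call $\theta$ its action on the $\Ext$ groups. Item (2) follows from \eqref{eq:infty} and Lemma~\ref{lem:Phi}(3), since $\Ext^1$ has no invariants.

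By Lemma~\ref{lem:Phi}, $\theta$ is trivial on $\Ext^1(W,W)=T_xX_0$, and $\Ext^2(W,W)$ has dimension two. The latter contains a nonzero product $a_1a_2=-a_2a_1$ of degree one classes coming from $S$, whose square is zero. It also contains $\eta\cdot\mathrm{id}$, where $\eta$ spans $H^2(\cO_{X_0})$, and the square of this class has trace $2\eta^2\neq0$. So these two classes form a basis. We have $\theta(\eta\cdot\mathrm{id})=-\eta\cdot\mathrm{id}$ and
\[
\theta(a_1a_2)=-(a_1a_2)^\vee=a_2^\vee a_1^\vee=a_2a_1=-a_1a_2 .
\]
There are thus no invariant obstructions. The self-dual deformations of $W$ form a formal scheme $U'$, smooth of relative dimension four over $\Def(X_0)$. Its closed fiber is the completion of $X_0$ at $x$, with the family $\Phi(I_{x'})$.

The fiber of $W$ at $x'$ is $R\Hom(I_{x'},I_x)[1]$. So the universal complex $\cW$ is a vector bundle of rank two away from $x$, and near $x$ it has the form $\cO\to\cO^{\oplus4}\to\cO$. Over the closed point of $\Def(X_0)$, the four entries of the second map generate the ideal of the diagonal, because their linear parts are given by the nondegenerate pairing on $\Ext^1(I_x,I_x)$. Hence these entries define the graph of a morphism $U'\to U$. It is an isomorphism, since it is one on the closed fibers. Off this graph the second map is surjective, and by self-duality the first map is then injective on fibers.
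\end{proof}

\subsection{The framing}
Choose coordinates $z_1,\dots,z_4$ on $U$ relative to $\Def(X_0)$, in such a way that $\Pi$ is given in $X_0$ by $z_3=z_4=0$ and is parametrized by $v_0+z_1v_1+z_2v_2$. Put $Y_3=Y_4=0$. Let
\[
\mathfrak B=U\times\widehat{\mathfrak m^{\oplus4}}\times\Spf\C[[\varepsilon]],
\]
where the hat denotes completion at the origin. Write $(\xi_1,\dots,\xi_4)$ for the point of the middle factor. We pull back $\cX$ and $\cC$ to $\mathfrak B$.

On the free module $\mathsf M=(\cO_{\mathfrak B}[u]/u^2)^{\oplus3}$ consider the operators
\[
Z_k=z_k+u(Y_k+\xi_k),\qquad k=1,\dots,4 .
\]
They commute, because $u^2=0$. So they make $\mathsf M$ into a module over a second copy of $\cO_U$, over $\Def(X_0)$, whose $k$-th coordinate acts by $Z_k$. Define
\[
\cH=\cW\otimes_{\cO_U}\mathsf M .
\]
Locally, $\cH$ is obtained by substituting the $Z_k$ in the differentials of $\cW$. It is a twisted perfect complex on $D\times\cX_{\mathfrak B}$, and its restriction to $u=0$ is $\cW^{\oplus3}$.

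Put $\cG=\Phi(\cE)$. By \eqref{eq:chart}, the fiber of $\cH$ over the closed point of $\mathfrak B$ is $\cG|_D$. Let $\mathfrak F\to\mathfrak B$ be the functor of deformations of $\cG$ on $\cC\times_{\mathfrak B}\cX$, framed by $\cH$ along $D$. Since $H^k(C,K(-D))=0$ for $k\leq0$, Lemma~\ref{lem:Phi}(3) gives
\begin{equation}\label{eq:ext}
\Ext^k(\cG,\cG(-D))=H^k(C,K(-D))\qquad\text{for }k\leq2 .
\end{equation}
In particular $\mathfrak F$ is pro-representable.

We let $G$ act on $\mathfrak F$ as follows. An isomorphism $\cW^\vee\cong\cW$ is unique up to a unit of $\cO_U$, so it is symmetric or skew. We choose one which extends the isomorphism given over $\Pi$ by \eqref{eq:transpose}. As $Y_k+\xi_k$ lies in $\mathfrak m$, we have $QZ_k(iu)^TQ^{-1}=Z_k(u)$. So $Q$ identifies $g^*\mathsf M^\vee$ with $\mathsf M$, where the dual is taken over $\cO_{\mathfrak B}[u]/u^2$. Together these give an isomorphism $g^*\cH^\vee\cong\cH$. Its fourth iterate is the identity, since $Q(Q^T)^{-1}=\diag(1,-1,-1)$. Over the closed point it is induced by \eqref{eq:sym}. Therefore $\cG'\mapsto g^*\cG'^\vee$ defines an action of $G$ on $\mathfrak F$ over $\mathfrak B$. By Lemma~\ref{lem:Phi}(2), the identification \eqref{eq:ext} is equivariant.

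\subsection{The deformation theorem}

\begin{thm}\label{thm:def}
In Setting~\ref{setting}, there is a closed formal subscheme $\Sigma\subset U$, smooth over $\Def(X_0,h)$ with relative coordinates $z_1,z_2$, with the following property. For a suitable map $\Sigma\to\Spf\C[[\varepsilon]]$, there is a twisted perfect complex on $\cC_\Sigma\times_\Sigma\cX_\Sigma$ whose restriction to the section $0$ is $\cW|_\Sigma^{\oplus3}$, and whose restriction to the section $\infty$ is pulled back from $\Def(X_0,h)$.
\end{thm}
\begin{proof}
By \ref{ss:def} and \eqref{eq:ext}, the fixed locus $\mathfrak F^G\to\mathfrak B$ has relative obstruction space $H^2(C,K(-D))^G$. The obstruction to lifting a tangent vector is a linear map
\[
\kappa:T_{\mathfrak B}=T_U\oplus\mathfrak m^{\oplus4}\oplus\C\partial_\varepsilon\longrightarrow H^2(C,K(-D))^G .
\]
We claim that $\kappa$ is surjective.

The directions $\mathfrak m^{\oplus4}$ deform the framing and leave it unchanged modulo $u$. They are thereby identified with $u\cdot T_xX_0\otimes\mathfrak m$, which is $H^1(K(-[0])|_0)^G$ by \eqref{eq:fiber0}. On them $\kappa$ is, up to sign, the connecting map $\partial$. By Proposition~\ref{prop:nodal}(2), we are left with a map
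\[
\bar\kappa:T_U\oplus\C\partial_\varepsilon\to\operatorname{coker}\partial
\]
from a space of dimension $26$ to a space of dimension $4$. Its kernel is the image of the tangent space of $\mathfrak F^G$. We bound this kernel in two steps.

First, the map $\mathfrak F^G\to\Def(X_0)$ factors through $\Def(X_0,h)$. Indeed, push the universal complex forward along the curve and take the determinant. By Proposition~\ref{prop:nodal}(1) the rank is even, so the result is an untwisted line bundle, and its class on $X_0$ is $-h$.

Second, consider a tangent vector of $\mathfrak F^G$ which maps to zero in $\Def(X_0)$. Let $(y,\lambda\partial_\varepsilon)$ be its image in $T_xX_0\oplus\C\partial_\varepsilon$. Over the closed point of $\Def(X_0)$, the framing is $\Phi(\cI\otimes\mathsf M)$. By \eqref{eq:ext}, our deformation therefore comes from an invariant framed deformation of $\cE$ on $S$. Proposition~\ref{prop:nodal}(3) gives $\lambda=0$. The deformation then defines an invariant section of $H^1(K)$ with value $y\otimes1$ at $0$. By Proposition~\ref{prop:main-component}(3), $y$ lies in $T_x\Pi$.

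It follows that $\dim\ker\bar\kappa\leq20+2=26-4$. So equality holds and $\kappa$ is surjective. Moreover, $\ker\bar\kappa$ is an extension of the tangent space of $\Def(X_0,h)$ by $T_x\Pi$.

Since $\mathfrak B$ is smooth and $\kappa$ is surjective, every obstruction can be killed by changing the lift to $\mathfrak B$. So $\mathfrak F^G$ is formally smooth. By our description of $\ker\bar\kappa$, the map $\mathfrak F^G\to\Def(X_0,h)\times\Spf\C[[z_1,z_2]]$ is surjective on tangent spaces, and hence has a section. Let $\Sigma$ be the image of this section in $U$, and pull back the universal complex to it. Its restriction to $0$ is given by the framing. Its restriction to $\infty$ is a self-dual deformation of $\Phi(\cE_\infty)$. By Lemma~\ref{lem:ends}(2), it is isomorphic to the pullback of its own restriction to $z_1=z_2=0$.
\end{proof}

\section{Constant cycle surfaces}\label{sec:surfaces}

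The class $h$ need not be ample on $X_0$. We therefore algebraize only after passing to a generic fiber.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work in Setting~\ref{setting}. Represent $\Def(X_0,h)$ by a small ball, and let $\cL$ be the line bundle of class $h$ on the universal family. Let $t_1$ be a very general point of the ball. Then $\Pic\cX_{t_1}=\Z h$. As $h$ lies in the positive cone, $\cL_{t_1}$ is ample by the projectivity criterion \cite{Huy99}. We show that $\cX_{t_1}$ contains a constant cycle surface.

\smallskip
\emph{Step 1: the generic fiber.} Let $\Delta$ be a linear disc containing $0$ and $t_1$, with coordinate $t$. After shrinking $\Delta$ slightly, finitely many sections of a power of $\cL$ embed all fibers outside a finite set which does not contain $t_1$. So $\cX_\Delta$ is bimeromorphic to a projective family $\cX'\to\Delta$, and is isomorphic to it outside that set. Put $k=\C((t))$, and let $X_k$ be the smooth projective fourfold obtained from $\cX'$ by base change.

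Near $t=0$, the graph of $\cX_\Delta\dashrightarrow\cX'$ is a proper modification of both families, supported on the central fibers. Such modifications do not change the rigid analytic generic fiber of the $t$-adic completion. That of $\cX_\Delta$ is thus the analytification of $X_k$. By rigid GAGA \cite{Kop74}, perfect complexes on the completion of $\cX_\Delta$ give perfect complexes on $X_k$. The same holds after taking the product with a projective curve over $\C[[t]]$.

Since $h\equiv\delta\pmod 2$, our gerbe is the gerbe of square roots of $\cL$. We untwist all complexes by tensoring with the tautological square root.

\smallskip
\emph{Step 2: a large orbit.} Each pair $(z_1,z_2)\in(t\C[[t]])^2$ defines a $\C[[t]]$-point of $\Sigma$ over $\Delta$, and so a point $p\in X_k(k)$. This gives a $k$-analytic immersion $\iota:(t\C[[t]])^2\to X_k(k)$. Let $W_p$ be the complex on $X_k$ induced by $\cW$.

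Theorem~\ref{thm:def} provides a family of perfect complexes on $X_k$, over a curve on which $0$ and $\infty$ lie in the same component $\P^1_k$. Its fiber at $0$ is $W_p^{\oplus3}$, and its fiber at $\infty$ does not depend on $p$. So the class $3[W_p]\in K_0(X_k)$ does not depend on $p$. The same is then true for the Chern classes of $W_p$ in $\CH^*(X_k)_\Q$.

On the other hand, $W_p$ is a vector bundle of rank two away from $p$. By the localization sequence, $c_3(W_p)=0$ and $c_4(W_p)$ is a multiple of $[p]$. Chern numbers are constant in a proper family, so the multiple can be computed on $X_0$. Tensoring by a line bundle does not change $c_4$ when the rank is two and $c_3=0$. By Markman's theorem \cite[Theorem~1]{Mar02}, the fourth Chern class of $\RHom_{X_0\times X_0}(\cI,\cI)[1]$ is the cohomology class of the diagonal. Hence $c_4(W_p)=[p]$.

All points in the image of $\iota$ thus lie in a single orbit under rational equivalence in $X_{\bar k}$. This orbit is a countable union of closed subvarieties. The preimage under $\iota$ of a subvariety of dimension at most one is closed and nowhere dense. By Baire's theorem, the orbit contains a surface. Now apply Lemma~\ref{lem:spec} to the Hilbert scheme of smooth fourfolds in the ambient projective space. The Zariski closure of the point defined by $X_k$ contains all the embedded fibers over $\Delta$. Therefore $\cX_{t_1}$ contains a constant cycle surface.

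\smallskip
\emph{Step 3: conclusion.} The moduli space of polarized fourfolds of $K3^{[2]}$-type of degree $16e-42$ and divisibility two is irreducible \cite{GHS10,Apo14}. The pairs $(\cX_{t_1},\cL_{t_1})$ are not contained in a countable union of proper closed subsets of it. By Lemma~\ref{lem:spec}, all its members contain a constant cycle surface.

Let $X$ and $h$ be as in the statement. Adding to $h$ sixteen times a sufficiently ample class, we may assume that $h$ is ample. Write $h=mh'$ with $h'$ primitive and ample. Then $m$ is odd, so $h'$ has divisibility two and $q(h')\equiv6\pmod{16}$. Thus $(X,h')$ belongs to one of the moduli spaces above, and $\dim S_2X\geq2$. Every projective fourfold of $K3^{[2]}$-type contains a uniruled divisor by \cite{CMP}, where exceptions occur only in dimension at least $16$. So $\dim S_1X\geq3$. The opposite inequalities are \cite[Theorem~1.3]{Voi16}.
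\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The two families carry polarizations of divisibility two and of square $22$ and $38$ respectively, see \cite{DV10,DM19}. So Theorem~\ref{thm:main} applies to them.

Suppose now that $X$ has Picard rank one, and let $Z\subset X$ be a constant cycle surface. It is Lagrangian by \cite[Corollary~1.2]{Voi16}. The kernel of the form $(\alpha,\beta)\mapsto\int_Z\alpha\beta$ on $H^2(X,\Q)$ is then a Hodge substructure containing $H^{2,0}$, so it equals $h^\perp$. Recall that $H^4(X,\Q)=\mathrm{Sym}^2H^2(X,\Q)$, and that
\[
\int\alpha^4=3q(\alpha)^2,\qquad\int c_2(X)\alpha^2=30q(\alpha),\qquad\int c_2(X)^2=828 .
\]
It follows that $[Z]$ is a positive multiple of $h^2-\frac{1}{30}q(h)c_2(X)$. This class has square $\frac{48}{25}q(h)^2>0$. Hence any two constant cycle surfaces meet, and their points have the same class.
\end{proof}

\begin{rmk}\label{rmk:limits}
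The congruence in Theorem~\ref{thm:main} is built into the construction. The main component has class $2H-3\delta$, and tails come in orbits of four. Attaching further tails therefore changes the class only by elements of $4H^2(S,\Z)$, which preserves both the divisibility and the square modulo $16$. To reach the other polarizations in this way, one would need a different rigid end.
\end{rmk}

\end{document}
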